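# Stationary Distributions in Almost-Linear Time, Regardless of Mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of computing the stationary distribution of a Markov chain with $n$ states and $m$ transitions. Directed Laplacian solvers do this in nearly-linear time for chains that mix in polynomially many steps. Their running time grows with the logarithm of the mixing time, which can be $\Omega(n)$ even for an unweighted digraph. We remove this dependence. For every irreducible chain, we approximate every stationary probability within a factor $e^{\pm\epsilon}$ using $m\,2^{O(\sqrt{\log n})}\log(1/\epsilon)$ arithmetic operations in expectation. The bound does not depend on the transition probabilities. It also holds for absorption probabilities, hitting times and personalized PageRank.

## 1 Introduction

Many questions about a Markov chain reduce to a linear system in its directed Laplacian. Examples include:

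- the stationary distribution;
- the probability, from each state, of reaching one set before another;
- the expected time, from each state, to reach a given set;
- personalized PageRank, and the value of a fixed policy with nonnegative rewards.

Such systems can be solved in nearly-linear time when they are polynomially conditioned [CKP+16, CKP+17, CKK+18]. For directed graphs this is a real restriction. Take a walk on a path that drifts away from the middle in both directions. It mixes in $2^{\Theta(n)}$ steps, and the stationary mass of each half is a function of the ratio of two exponentially small crossing probabilities. A solver with an additive guarantee needs $\Theta(n)$ digits of accuracy to see this ratio, so its running time becomes at least quadratic.

We show that slow mixing costs almost nothing. Write $x\approx_\epsilon y$ when $e^{-\epsilon}y\le x\le e^{\epsilon}y$ holds in every entry.

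**Theorem 1.** *There is a randomized algorithm that takes an irreducible Markov chain with $n$ states and $m$ nonzero transition probabilities, and $\epsilon\in(0,1/2)$, and outputs $\tilde\pi\approx_\epsilon\pi$, where $\pi$ is the stationary distribution. The output is always correct. The expected number of operations is*
$$m\cdot 2^{O(\sqrt{\log n})}\cdot\log(1/\epsilon).$$

The other items on the list are covered by the following consequence.

**Corollary 2.** *Let $Q$ be an $n\times n$ substochastic matrix with at most $m\ge n$ nonzero entries and $I-Q$ invertible, and let $b\ge0$. Both $(I-Q)^{-1}b$ and $b^\top(I-Q)^{-1}$ can be computed up to $\approx_\epsilon$ within the same bound.*

We count arithmetic operations and comparisons on real numbers, and we do not analyze bit complexity.

### 1.1 Related Work and Techniques

The classical method with an entrywise guarantee is the cubic-time elimination of Grassmann, Taksar and Heyman [GTH85], analyzed by O'Cinneide [OC93]. Cohen et al. [CKP+16] reduced the computation of stationary distributions to Eulerian Laplacian systems, which were later solved in almost-linear [CKP+17] and nearly-linear time [CKK+18]. These algorithms have normwise error and depend polylogarithmically on the mixing time or condition number.

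The closest work to ours concerns fast entrywise approximation [CGN+24]. For polynomially bounded integer inputs, Ghadiri, Nguyen and Yang [GNY25] gave an $mn^{1+o(1)}$ algorithm in the directed case, which computes the whole inverse. Farfan, Ghadiri and Yang [FGY25] solved a single *symmetric* diagonally dominant system in almost-linear time. Both papers bound bit operations. For general directed chains we know of no earlier subquadratic bound, even for unweighted graphs of bounded degree and constant $\epsilon$.

Our starting point is the parallel arborescence sampler of Anari, Hu, Saberi and Schild [AHSS21], which must cope with exponentially long cover times. They rescale the graph by its stationary distribution to make it Eulerian, and they cluster the vertices hierarchically by edge weight. Building on [BPS18], they show that only polynomially many steps of the walk matter at each node of this hierarchy.

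We use the same hierarchy to cope with exponentially long mixing times. We cannot construct it as they do, because it is defined by the distribution we are trying to compute. Instead we discover it from the bottom up, contracting each cluster once the ratios of $\pi$ inside it are known. Contraction of this kind goes back to Simon and Ando [SA61], and the resulting hierarchy resembles that of Freidlin and Wentzell [FW84].

This leaves chains that are absorbed after polynomially many steps, whose solutions may still have exponentially small entries. For these we use the threshold decay framework of [GNY25, FGY25], which determines entries from largest to smallest by solving small systems. The framework needs a prediction of which entries come next. In [FGY25] the prediction comes from low-diameter covers, which rely on symmetry. Ours comes from stored endpoints of walks of geometrically increasing lengths, in the spirit of the doubling trick of [Ten95, AHSS21]. We extract these endpoints by the subsampling method familiar from streaming algorithms [JST11].

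### 1.2 Overview of the Algorithm

We maintain a set of *roots* that the walk reaches in polynomially many steps from anywhere. At first every vertex is a root. In each phase we split the graph into basins, one per root, and compute the flow that each root sends through its basin. An edge that carries far more flow than leaks out of the basin reveals the ratio of $\pi$ at its endpoints, and we contract it. After these contractions an $\Omega(1/\log n)$ fraction of the roots can be dropped. Section 3 gives this reduction.

Sections 4 and 5 compute the flows. We build a sparse graph of shortcuts in which the solution grows by at most a polynomial factor along each arc, and from any vertex a short path either doubles the solution or reaches a source. Breadth-first search in this graph predicts the next entries.

This gives inverse-polynomial accuracy. Section 6 verifies the answer and improves it to any accuracy.

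## 2 Preliminaries

Logarithms are in base 2. The notation $\tilde O(\cdot)$ hides powers of $\log N$, where $N$ is a parameter that will be polynomial in $m$.

### 2.1 Graph Theory Notation

We work with strongly connected directed multigraphs without loops, with weights $a(e)>0$. Let $d(v)$ be the total weight leaving $v$.

A vector $x\ge0$ on the vertices induces the *flow* $f(e)=x(u)a(e)$ on each edge $e=(u,v)$. The *imbalance* of $x$ is the sum over all vertices of the absolute net outflow. A *stationary measure* is a positive vector $\pi$ of imbalance zero, and it is unique up to scale. If the weights are the off-diagonal transition probabilities of a chain, then $\pi$ is proportional to its stationary distribution.

We write $w(e)=\pi(u)a(e)$ for the flow of $\pi$, and $W(v)=\pi(v)d(v)$. The weights $w$ are Eulerian. They are used only in the analysis.

### 2.2 Random Walks and Arborescences

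The walk on the graph leaves $v$ along $e$ with probability $a(e)/d(v)$. Its stationary distribution is proportional to $W$. Hence an excursion from $u$ back to $u$ traverses $e$ an expected $w(e)/W(u)$ times.

For $u\notin R$, define the *escape flow*
$$c(u,R)=W(u)\cdot\Pr_u[\text{the walk hits }R\text{ before returning to }u].$$
The expected number of visits to $u$ before hitting $R$ is $W(u)/c(u,R)$ for a walk started at $u$, and at most this for any other start.

The quantity $1/c(u,v)$ equals the commute time between $u$ and $v$ divided by $\sum_t W(t)$ [AF02, Chapter 2]. It is therefore symmetric and satisfies the triangle inequality.

Let $\tau_v(a)$ be the sum, over arborescences directed toward $v$, of the product of their edge weights. The Markov chain tree theorem [AT89] says that $\tau(a)$ is a stationary measure. Each product has $n-1$ factors, which gives the following.

**Lemma 3.** *If $a'\approx_\eta a$ and $\pi$ is stationary for $a$, then $a'$ has a stationary measure $\pi'\approx_{(n-1)\eta}\pi$.*

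### 2.3 Linear System Solvers

A substochastic matrix $Q$ defines a walk that is killed with the missing probability. The *size* of $Q$ is its dimension plus its number of nonzero entries. Its *lifetime* is the largest row sum of $\sum_{t\ge0}Q^t$. Passing to a principal submatrix cannot increase the lifetime.

We use the solver for strictly diagonally dominant systems that results from combining [CKP+16] with [CKK+18].

**Theorem 4** ([CKP+16, CKK+18]). *Let $Q$ be substochastic of size $m\le N$, let $\beta,\eta\in[N^{-O(1)},1]$, and let $\|b\|_\infty\le1$. With high probability, $\tilde O(m)$ operations suffice to compute $(I-(1-\beta)Q)^{-1}b$ or $b^\top(I-(1-\beta)Q)^{-1}$ with additive error $\eta$ in each entry.*

These systems have condition number $N^{O(1)}$, so a solution can be checked through its residual. Repetition then makes the failure probability any inverse power of $N$, and we ignore it below.

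If $Q$ has lifetime $T\le N^{O(1)}$, the theorem also holds with $\beta=0$. Indeed, the inverses for $0$ and for $\beta$ differ by a nonnegative matrix with row sums at most $\beta T^2$.

## 3 Reduction to Short-Lived Chains

In this section we assume the following entrywise version of Theorem 4, which is proved in Section 5.

**Theorem 5.** *Let $N\ge100$, let $Q$ be substochastic with size $m\le N$ and lifetime at most $N$, and let $b\ge0$. With probability at least $1-1/N$, either of $(I-Q)^{-1}b$ and $b^\top(I-Q)^{-1}$ can be computed up to $\approx_{1/N}$ in $m\,2^{O(\sqrt{\log N})}$ operations.*

For the rest of the section, $n$ and $m$ count the vertices and edges of the original graph. They remain upper bounds after contraction.

### 3.1 Hierarchical Escape Bounds

For each threshold, take the connected components formed by the edges whose Eulerian weight is at least that threshold, ignoring directions. These components form a hierarchy. Let $B(u,v)$ be the largest threshold at which $u$ and $v$ are connected, with $B(u,u)=\infty$, and let $B(u,R)=\max_{r\in R}B(u,r)$. Note that
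$$B(u,R)\ge\min\{B(u,v),B(v,R)\}.$$

The next lemma is the form in which we use the exploration bound of [AHSS21].

**Lemma 6.** *For $u\notin R$, we have $B(u,R)/n\le c(u,R)\le m\,B(u,R)$.*

*Proof.* An edge $e$ between $s$ and $t$, in either direction, gives $c(s,t)\ge w(e)$. The triangle inequality along a simple path gives $1/c(u,r)\le n/B(u,r)$. Since $c(u,R)\ge c(u,r)$ for every $r\in R$, the lower bound follows.

Let $C$ be the set of vertices connected to $u$ by edges of weight strictly greater than $B(u,R)$. It is disjoint from $R$. An excursion that reaches $R$ must use one of the at most $m$ edges leaving $C$, and it uses each with probability at most $B(u,R)/W(u)$. ∎

**Definition 7.** A nonempty set $R$ is a *$K$-cover* if $w(e)\le K\,B(u,R)$ for every edge $e=(u,v)$.

Before hitting a $K$-cover, the walk traverses each edge $e=(u,v)$ at most $w(e)/c(u,R)\le nK$ times in expectation. So the walk killed on $R$ has lifetime at most $mnK$.

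### 3.2 Contracting Heavy Edges

A nearly balanced vector is nearly proportional to $\pi$ wherever its flow is large.

**Lemma 8.** *Let $x\ge0$ have imbalance $\iota$ and flow $f$. Fix $u$, and put $\rho=x(u)/\pi(u)$. For every $v\ne u$,*
$$|x(v)-\rho\pi(v)|\le \frac{\iota\,\pi(v)}{c(v,u)}.$$
*In particular, if $e=(u,v)$ has $f(e)\ge\iota/\delta$ and $f(e)>0$, then $x(v)/x(u)$ is within a factor $1\pm\delta$ of $\pi(v)/\pi(u)$.*

*Proof.* The signed vector $z=x-\rho\pi$ vanishes at $u$, and it has the same net outflow $\sigma(t)$ as $x$ at every vertex $t$. Solving these equations on $V\setminus\{u\}$ gives
$$z(v)d(v)=\sum_{t\ne u}\sigma(t)\,G(t,v),$$
where $G(t,v)$ is the expected number of visits to $v$ from $t$ before hitting $u$. The first claim follows from $G(t,v)\le W(v)/c(v,u)$. For the second, use $c(v,u)\ge w(e)=f(e)/\rho$. ∎

Suppose some edges $(u,v)$ are *marked*, each with an $\approx_{4\delta}$ estimate of $\pi(v)/\pi(u)$. We *contract* them as follows. In each connected component $C$ of marked edges, choose a vertex $v_C$ and set $y(v_C)=1$. Extend $y$ to $C$ along a spanning tree, using the estimates. Then merge each component into a single vertex, give each edge $e=(u,v)$ the weight $y(u)a(e)$, and delete loops.

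**Lemma 9.** *Let $\delta\le1/(8n^2)$. The contracted graph has a stationary measure $\pi'$ with $y(v)\pi'(C)\approx_{4n^2\delta}\pi(v)$ for all $v\in C$. If $w(e)\le K\,B(u,R)$ for every unmarked edge $e=(u,v)$, then the image of $R$ is a $4K$-cover.*

*Proof.* We have $y(v)\approx_{4n\delta}\pi(v)/\pi(v_C)$. If these were equalities, $C\mapsto\pi(v_C)$ would be stationary. Lemma 3 now gives the first claim.

It follows that the Eulerian weight of each surviving edge changes by a factor of at most 2. Paths remain connected after contraction, so $B(u,R)$ decreases by a factor of at most 2. Every surviving edge is unmarked, which gives the second claim. ∎

### 3.3 Eliminating Roots

Fix a target accuracy $\gamma\in(0,1/2)$, and set
$$s=\lceil\log n\rceil,\qquad \delta=\frac{\gamma}{30n^2s^2},\qquad K=\frac{32mn}{\delta}.$$
Tildes denote computed estimates.

> **Algorithm 1: One phase.** The input is a graph with a $K$-cover $R$, where $|R|\ge2$.
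>
> 1. Give the roots $r\in R$ distinct $s$-bit names, and label each root by its name. For every other vertex $v$ and position $i$, estimate within $1/6$ the probability that the first root hit from $v$ has $i$th bit 1. Round these estimates to obtain the label of $v$. Let $V_r$ be the set of vertices labeled by the name of $r$.
> 2. For each root $r$, define $x_r$ by $x_r(r)=1$, $x_r=0$ outside $V_r$, and net outflow zero on $V_r\setminus\{r\}$. Let $f_r$ be its flow and $\lambda_r$ the total flow leaving $V_r$. Compute $\tilde x_r\approx_\delta x_r$. Mark the edges with $\tilde f_r(e)\ge4\tilde\lambda_r/\delta$.
> 3. For each $r$, choose a position $i$ such that at least $\tilde\lambda_r/s$ of the estimated flow enters vertices whose label differs from that of $r$ in position $i$. The *type* of $r$ is the pair consisting of $i$ and the $i$th bit of $r$. Remove the roots of the most frequent type, and call the remaining set $R'$. Contract the marked edges.
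> 4. In the new graph, define $x$ by $x=0$ on the image of $R'$ and net outflow 1 elsewhere. Compute $\tilde x\approx_\delta x$. Mark and contract the edges with $\tilde f(e)\ge4n/\delta$.
>
> The estimate attached to a marked edge $(u,v)$ is $\tilde x_r(v)/\tilde x_r(u)$ in Step 2 and $\tilde x(v)/\tilde x(u)$ in Step 4.

**Lemma 10.** *With high probability, all estimates on marked edges are accurate up to $\approx_{4\delta}$, and the phase ends with a $K$-cover of size at most $(1-\frac1{2s})|R|$. The phase takes $m\,2^{O(\sqrt{\log(m/\gamma)})}$ operations.*

*Proof.* Strong connectivity gives $\lambda_r>0$. The imbalance of $x_r$ is $2\lambda_r$, and that of $x$ is at most $2n$. So every marked edge has true flow at least $1/\delta$ times the relevant imbalance, and Lemma 8 gives the accuracy of the estimates. There are at most $2s$ types, which gives the size bound.

*A removed root escapes to $R'$.* Let $r$ be removed, and let $i$ be its chosen position. For an edge $e$ leaving $V_r$, the probability that an excursion from $r$ first leaves $V_r$ along $e$ is $f_r(e)/d(r)$. So with probability at least $\lambda_r/(2s\,d(r))$, the excursion leaves to a vertex whose label differs from that of $r$ in position $i$.

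From such a vertex, with probability at least $1/3$, the first root hit also differs from $r$ in position $i$. That root has a different type from $r$, so it lies in $R'$. Thus $R'$ is nonempty and $c(r,R')\ge\pi(r)\lambda_r/(6s)$. By Lemma 6,
$$\pi(r)\lambda_r\le6sm\,B(r,R').\tag{1}$$

*The cover after Step 3.* Let $e=(u,v)$ be unmarked in Step 2, and choose $r\in R$ with $w(e)\le K\,B(u,r)$. Suppose that $r$ is removed. We claim that
$$w(e)\le 8Kn\,\pi(r)\lambda_r/\delta.\tag{2}$$
Otherwise $B(u,r)\ge4n\,\pi(r)\lambda_r$. Lemma 8 with base vertex $r$, together with Lemma 6, then gives
$$|\pi(r)x_r(u)-\pi(u)|\le\pi(u)\,\frac{2n\,\pi(r)\lambda_r}{B(u,r)}\le\frac{\pi(u)}2.$$
This also holds trivially when $u=r$. Hence $f_r(e)\ge w(e)/(2\pi(r))\ge8\lambda_r/\delta$, and $e$ would have been marked. This proves (2).

Put $K_1=48Knsm/\delta$. By (1) and (2),
$$w(e)\le K_1\min\{B(u,r),B(r,R')\}\le K_1B(u,R').$$
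The final inequality $w(e)\le K_1B(u,R')$ is immediate if $r$ is not removed. By Lemma 9, the image of $R'$ is a $4K_1$-cover.

*The cover after Step 4.* Work in the graph produced by Step 3, and continue to write $R'$ for its roots. For $u\notin R'$, the quantity $x(u)d(u)$ is the expected number of visits to $u$ before hitting $R'$, summed over all starting vertices. It is at least $W(u)/c(u,R')$. So an unmarked edge $e=(u,v)$ satisfies
$$\frac{8n}\delta\ge f(e)\ge\frac{w(e)}{c(u,R')}\ge\frac{w(e)}{m\,B(u,R')}.$$
By Lemma 9, the phase ends with a cover whose constant is $32mn/\delta=K$.

*Running time.* Step 1 makes $s$ calls to Theorem 4. After multiplying entry $v$ by $d(v)$, the unknown part of each of $x_r$ and $x$ has the form $b^\top(I-Q)^{-1}$. Here $b\ge0$, and $Q$ is the walk restricted to a set that avoids a $4K_1$-cover. Its lifetime is therefore $\operatorname{poly}(m/\gamma)$. The sets $V_r$ are disjoint, so these matrices have total size $O(m)$. Apply Theorem 5 with $N$ a sufficiently large polynomial in $m/\gamma$. ∎

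**Proposition 11.** *With probability at least $1/2$, a stationary measure can be computed up to $\approx_\gamma$ in $m\,2^{O(\sqrt{\log(m/\gamma)})}$ operations.*

*Proof.* Start with the $K$-cover $R=V$. After at most $3s^2$ phases a single root $r$ remains. Taking $V_r$ to be the entire remaining graph makes $x_r$ stationary, and we compute it up to $\approx_\delta$ by Theorem 5. Undo the contractions using Lemma 9. The errors add up to at most $6s^2\cdot4n^2\delta+\delta\le\gamma$. ∎

## 4 Sampling Shortcuts

In this section and the next, $Q$ is as in Theorem 5. It is indexed by a set $V$ of $n\le m$ vertices. Our goal here is the following sparse summary of where the walk can go.

**Theorem 12.** *There is $L=2^{O(\sqrt{\log N})}$ for which we can construct, in $m\,2^{O(\sqrt{\log N})}$ operations, a digraph $H$ on $V$ with these properties.*

1. *$H$ contains every pair $(u,v)$ with $Q(u,v)\ge N^{-8}$.*
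2. *If $h\ge0$ and $h\ge Qh$, then $h(u)\ge N^{-8}h(v)$ for every arc $(u,v)$ of $H$.*
3. *Fix $v$ and $S$ such that the walk from $v$ hits $S$ with probability at least $1/4$. With probability at least $1-N^{-3}$, there is a path of length at most $L$ from $v$ to $S$ in $H$.*

Let $Q^\circ$ be $Q$ with its entries below $N^{-8}$ replaced by zero. Set
$$M=2^{\lceil\sqrt{\log N}\rceil+4},\qquad J=\lceil2\sqrt{\log N}\rceil,\qquad D=4M^2.$$
Then $D\le N^3$ and $N^2\le M^J\le N^{O(1)}$.

For $0\le j\le J$, let $T_j$ be a geometric time, independent of the walk, with $\Pr[T_j=t]=M^{-j}(1-M^{-j})^t$ for $t\ge0$. In particular $T_0=0$. The position of the $Q^\circ$-walk at time $T_j$ is described by the substochastic matrix
$$\Gamma_j=M^{-j}\bigl(I-(1-M^{-j})Q^\circ\bigr)^{-1}.$$

### 4.1 Extracting Endpoints

The matrix $\Gamma_j$ may be dense, but we can sample from all its rows at once.

**Lemma 13.** *For each $j$, using $\tilde O(mD)$ operations, we can give every vertex $z$ a list of $\tilde O(D)$ vertices $u$, each with $\Gamma_j(z,u)\ge N^{-8}$. For any fixed $z$ and $S$ with $\Gamma_j(z,S)\ge1/D$, the list of $z$ meets $S$ with probability at least $1-N^{-4}$.*

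*Proof.* Name the vertices by $s=\lceil\log N\rceil$ bits. For each power of two $\kappa\in[1/(4Dn),1]$, repeat the following trial $O(D\log^3N)$ times.

Form a set $A$ by including each vertex independently with probability $q=\kappa/(20s)$. Each bit position splits $A$ into two parts. Using $O(s)$ calls to Theorem 4, estimate the $\Gamma_j(z,\cdot)$-mass of $A$ and of every part, for all $z$, within $\kappa/(100s)$.

Say that $z$ *accepts* if its estimate for $A$ is at least $\kappa/2$ and, in every position, its estimate for one of the two parts is at most $\kappa/(8s)$. The other parts then spell a name $u$, which we add to the list of $z$. By a union bound over the positions,
$$\Gamma_j(z,u)\ge0.49\kappa-s\cdot\frac{0.135\kappa}{s}\ge\frac\kappa3\ge N^{-8}.$$

Now fix $z$ and $S$. The entries of row $z$ below $1/(2Dn)$ have total mass at most $1/(2D)$. So for one of the $O(\log N)$ values of $\kappa$, the set
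$$S'=\{u\in S:\kappa\le\Gamma_j(z,u)<2\kappa\}$$
satisfies $\kappa|S'|=\Omega(1/(D\log N))$.

For $u\in S'$, consider the event that $u\in A$ and $\Gamma_j(z,A\setminus\{u\})\le\kappa/(10s)$. By independence and Markov's inequality, it has probability at least $q/2$. On this event, $z$ accepts and lists $u$. The events for distinct $u$ are disjoint, so a trial succeeds with probability at least $q|S'|/2=\Omega(1/(D\log^2N))$. Repetition gives the claim. ∎

Let $H$ consist of the nonzero pairs of $Q^\circ$, together with arcs from each vertex to the members of its lists for all $j\le J$.

### 4.2 Bounding the Number of Hops

The lists record typical endpoints, whereas the walk may touch $S$ only briefly. The next lemma shows that control of typical endpoints at every time scale controls the whole trajectory.

**Lemma 14.** *Let $\phi$ be an integer-valued function on $V$, extended by its maximum value to the killed state. Suppose that*

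1. *$\phi(v)\ge\phi(u)-1$ whenever $Q^\circ(u,v)>0$, and*
2. *$\Gamma_j\bigl(z,\{\phi\le\phi(z)-2\}\bigr)\le1/D$ for all $z$ and $j$.*

*Define $L_0=1$ and $L_{j+1}=3L_j+8M^2$. From any start, the probability that $\phi$ falls at least $L_j$ below its initial value along the $Q^\circ$-walk by time $T_j$ is at most $1/M$.*

*Proof.* The case $j=0$ holds because $T_0=0$. Assume the claim for $j$.

The function $\phi$ falls by at most one in a step, so the walk meets each lower level exactly when it first reaches it. The strong Markov property and the memorylessness of $T_j$ therefore bound the probability of a fall of $3L_j$ by time $T_j$ by $M^{-3}$.

Select each of the times $0,1,2,\dots$ independently with probability $M^{-j}$, and cut time into blocks that end at the selected times. Then $T_{j+1}$ has the law of the last time in block number $Z$, where $Z$ is an independent geometric variable with mean $M$.

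Call a block *bad* if, relative to its first time, $\phi$ falls by at least $3L_j$ somewhere in the block or by at least 2 at its last time. Each block is bad with probability at most $M^{-3}+1/D$. So the probability that $Z>4M^2$, or that one of the first $Z$ blocks is bad, is at most
$$\frac1{4M}+M\left(\frac1{M^3}+\frac1{4M^2}\right)\le\frac1M.$$
Outside this event, $\phi$ falls by at most 2 from the start of one block to the start of the next. Its total fall stays below $8M^2+3L_j=L_{j+1}$. ∎

*Proof of Theorem 12.* Take $L=L_J\le5\cdot3^JM^2$. The running time and Property 1 are immediate. Property 2 follows from Lemma 13, since $h\ge Qh\ge Q^\circ h$ implies $h\ge\Gamma_jh$.

For Property 3, set $S_0=S$. Obtain $S_{i+1}$ from $S_i$ by adding every $z$ such that $Q^\circ(z,S_i)>0$ or $\Gamma_j(z,S_i)\ge1/D$ for some $j$. These sets do not depend on the randomness of $H$. By Lemma 13 and a union bound, with probability at least $1-N^{-3}$ every vertex of every $S_{i+1}\setminus S_i$ has an arc into $S_i$. It remains to show that $v\in S_L$.

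Let $\phi(z)$ be the least $i$ with $z\in S_i$, capped at $L$. This function satisfies both hypotheses of Lemma 14.

The $Q$-walk uses an entry below $N^{-8}$ with probability at most $N\cdot nN^{-8}\le1/N$. It is alive at time $T_J$ with probability at most $NM^{-J}\le1/N$. So the $Q^\circ$-walk from $v$ hits $S$ by time $T_J$ with probability at least $1/4-2/N>1/M$. Since $\phi=0$ on $S$, Lemma 14 forces $\phi(v)<L$. ∎

## 5 Solving Short-Lived Chains

Let $h=(I-Q)^{-1}b$, so that $h=b+Qh\ge Qh$. We first choose the sets to which Theorem 12 will be applied.

For each $v$ with $h(v)>0$, let $S_v$ consist of the vertices $u$ such that $h(u)\ge2h(v)$ or
$$b(u)+\sum_{t:\,h(t)\ge2h(v)}Q(u,t)h(t)\ \ge\ \frac{h(v)}{2N}.\tag{3}$$

**Lemma 15.** *The walk from $v$ hits $S_v$ with probability at least $1/4$.*

*Proof.* Assume $v\notin S_v$. Let $A=\{u:h(u)<2h(v)\}$, and let $b_A(u)$ be the left side of (3). On $A$ we have $h=b_A+Q_Ah$, where $Q_A$ is the principal submatrix on $A$.

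Unroll this identity from $v$ until the walk is killed or reaches $S_v$. The terms $b_A$ collected before then contribute at most $N\cdot h(v)/(2N)$. If the walk stops in $A\cap S_v$, the remaining term is less than $2h(v)$. Otherwise there is no remaining term. Hence
$$h(v)\le h(v)/2+2h(v)\Pr_v[\text{hit }S_v].\qquad∎$$

With probability at least $1-N^{-2}$, the graph $H$ has a path of length at most $L$ from every such $v$ to $S_v$. We assume this from now on. Put $L'=(L+1)\lceil5\log N\rceil$.

> **Algorithm 2: Solving in decreasing order.** Start with the unsolved set $U=V$, and repeat the following while $U$ is nonempty.
>
> 1. For $u\in U$, maintain $b'(u)=b(u)+\sum_{v\notin U}Q(u,v)\tilde h(v)$. Let $\theta=\max_{u\in U}b'(u)$. If $\theta=0$, set $\tilde h=0$ on $U$ and stop.
> 2. Call $u\in U$ a *seed* if $b'(u)\ge\theta N^{-8}$ or if $u$ has an arc of $H$ leaving $U$. Let $\Omega$ be the set of vertices that reach a seed by a path of $H$ inside $U$ of length at most $L'$.
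> 3. Using Theorem 4, compute $\tilde g$ within $\theta N^{-3}$ of $g=(I-Q_\Omega)^{-1}b'_\Omega$ in every entry.
> 4. For each $u\in\Omega$ with $\tilde g(u)\ge\theta/2$, set $\tilde h(u)=\tilde g(u)$ and remove $u$ from $U$.

The vertex attaining $\theta$ is a seed and has $g\ge\theta$, so it is removed. There are therefore at most $n$ iterations.

**Lemma 16.** *After $k$ iterations, $\tilde h\approx_{10k/N^3}h$ outside $U$. Each iteration reduces $\theta$ by a factor of at least $3/2$.*

*Proof.* Assume the first claim after $k$ iterations. Then $h'=(I-Q_U)^{-1}b'$ satisfies $h'\approx_{10k/N^3}h$ on $U$, because all coefficients are nonnegative. In particular $h'$ and $h$ are within a factor of 2, and
$$h\le2N\theta\quad\text{on }U.\tag{4}$$
This also justifies stopping when $\theta=0$.

We claim that every $v\in U$ with $h(v)\ge\theta N^{-3}$ belongs to $\Omega$. Follow the path of length at most $L$ from $v$ to $S_v$. If it leaves $U$, the vertex just before it first does so is a seed.

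Otherwise the path ends at some $u\in U\cap S_v$. If $h(u)<2h(v)$, then (3) holds, and one of its at most $2N$ terms is at least $\theta/(4N^5)$. There are two cases.

- The term is $b(u)$, or it is $Q(u,t)h(t)$ with $t\notin U$. Then $b'(u)\ge\theta/(8N^5)$, so $u$ is a seed.
- The term is $Q(u,t)h(t)$ with $t\in U$. Then (4) gives $Q(u,t)\ge1/(8N^6)$, so $(u,t)$ is an arc of $H$. Moreover $h(t)\ge2h(v)$.

Thus within $L+1$ arcs inside $U$, we either reach a seed or double $h$. By (4), at most $\log(2N^4)$ doublings are possible. So $v\in\Omega$, as claimed.

It follows that $h'\le2\theta N^{-3}$ on $U\setminus\Omega$. Stopping the $Q_U$-walk when it leaves $\Omega$ gives $0\le h'-g\le2\theta N^{-3}$ on $\Omega$. Hence $|\tilde g-h'|\le3\theta N^{-3}$ there. Each newly solved entry therefore satisfies $\tilde h\approx_{10/N^3}h'$, which completes the induction.

Each vertex that remains unsolved has $h'\le\theta/2+3\theta N^{-3}$. Since $h'=b'+Q_Uh'$, its next value of $b'$ is at most $e^{10/N^3}h'\le2\theta/3$. ∎

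*Proof of Theorem 5.* By Lemma 16, the final error is at most $10n/N^3\le1/N$.

For the running time, consider an iteration with threshold $\theta$. Every previously solved vertex has $h\ge\theta/4$, so every seed has $h\ge\theta N^{-8}/4$. Property 2 of Theorem 12 and (4) give
$$\tfrac14\,\theta N^{-8(L'+1)}\le h(v)\le2N\theta\qquad\text{for all }v\in\Omega.$$
Since $\theta$ decreases geometrically, each vertex belongs to $\Omega$ in $O(L'\log N)$ iterations.

Keep the values $b'$ in a balanced search tree, and keep a list of the unsolved vertices with an arc leaving $U$. Update both when a vertex is solved, and find $\Omega$ by backward breadth-first search. An iteration then costs $\tilde O(1)$ per vertex of $\Omega$ and per incident entry of $Q$ or arc of $H$. The total is
$$\tilde O\bigl(L'(m+|H|)\bigr)=m\,2^{O(\sqrt{\log N})}.$$

To compute $b^\top(I-Q)^{-1}$, we reverse time. The entries of $\mathbf 1^\top(I-Q)^{-1}$ lie in $[1,N^2]$. Approximate them within $1/(4N)$ by Theorem 4. This gives a positive vector $x\le2N^2$ with $x^\top(I-Q)\ge\frac12\mathbf 1^\top$.

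Let $X=\operatorname{diag}(x)$ and $\hat Q=X^{-1}Q^\top X$. The row sums of $\hat Q$ are at most $1-1/(4N^2)$, so its lifetime is at most $4N^2$. Finally,
$$(I-Q^\top)^{-1}b=X(I-\hat Q)^{-1}X^{-1}b,$$
and the case already proved applies with $4N^2$ in place of $N$. ∎

## 6 Verification and Refinement

We return to a strongly connected graph with weights $a$. Let $y>0$ be a candidate stationary measure, with flow $f$. Take a maximum spanning tree for $f$, ignoring directions.

Removing a tree edge $e$ splits the vertices into two sides. Let $\xi(e)$ be the net flow out of the side containing the tail of $e$, divided by $f(e)$. Set $\xi=0$ off the tree. All these numbers can be computed in $O(m\log m)$ operations by summing net outflows over subtrees.

**Lemma 17.** *If $y\approx_\gamma\pi$ with $\gamma\le1$, then $\|\xi\|_\infty\le2m\gamma$. Conversely, if $\|\xi\|_\infty\le\eta\le1/2$, then $y$ is stationary for the weights $a(1-\xi)$, and $y\approx_{2n\eta}\pi$ for some stationary measure $\pi$ of $a$.*

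*Proof.* The flow $w$ is balanced across every cut, and $|f-w|\le2\gamma f$. No edge across the cut of a tree edge $e$ has flow larger than $f(e)$. This proves the first claim.

The flow $f(1-\xi)$ is balanced across the cut of every tree edge, and hence at every vertex. Lemma 3 gives the last claim. ∎

To obtain accuracy $\gamma$ with certainty, run Proposition 11 with accuracy $\gamma/(4mn)$, and accept if $\|\xi\|_\infty\le\gamma/(2n)$. Restart if the test fails, or if the run fails to produce a positive vector within its time bound. For $\gamma=m^{-O(1)}$ the expected cost is $m\,2^{O(\sqrt{\log m})}$.

Lemma 17 also shows that the true graph is a small, known perturbation of a graph for which $y$ is exact. We refine $y$ by magnifying this perturbation until its effect can be measured.

**Lemma 18.** *Let $\gamma\le\gamma_0=(400mn)^{-2}$. An $\approx_\gamma$ approximation of a stationary measure can be improved to an $\approx_{\gamma/2}$ approximation using one call at accuracy $\gamma_0/1000$ and $O(m\log m)$ further operations.*

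*Proof.* Fix a vertex $o$, and scale the given approximation $y$ so that $y(o)=1$. Define
$$a_t=a\cdot\bigl(1-(1-t)\xi\bigr),\qquad g_v(t)=\frac{\tau_v(a_t)}{y(v)\,\tau_o(a_t)}.$$
Then $g_v(0)=1$ and $y(v)g_v(1)=\pi(v)/\pi(o)$.

Put $\rho=1/(40mn\gamma)$. For complex $t$ with $|t|\le\rho$, each ratio $a_t(e)/a_0(e)$ is within $4m\gamma\rho=1/(10n)$ of 1. The weight of each arborescence, and hence each $\tau_v$, is therefore multiplied by a factor within $0.11$ of 1. So $g_v$ is analytic on this disc and $|g_v|\le2$. Cauchy's estimates give
$$|g_v(t)-1-g_v'(0)t|\le4(t/\rho)^2\qquad\text{for }0\le t\le\rho/2.$$

Take $t=\gamma_0/\gamma$, which lies in $[1,\rho/2]$. The weights $a_t$ are positive. One call on these weights gives estimates $\tilde g_v$ of all the values $g_v(t)$, with error at most $\gamma_0/100$. Then
$$\left|1+\frac{\tilde g_v-1}{t}-g_v(1)\right|\le\frac{4t+4}{\rho^2}+\frac{\gamma_0}{100t}\le0.09\gamma.$$
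Since $g_v(1)\ge1/2$, multiplying $y(v)$ by $1+(\tilde g_v-1)/t$ gives the required approximation. ∎

*Proof of Theorem 1.* Obtain accuracy $\gamma_0$ with certainty, apply Lemma 18 until the error is at most $\epsilon/2$, and normalize. This takes $O(\log(1/\epsilon))$ verified calls at inverse-polynomial accuracy. The bound follows because $m\le n^2$. ∎

*Proof of Corollary 2.* Assume $b\ne0$. In each graph below, we add a vertex $o$ and discard loops, edges of weight zero, and vertices not reachable from $o$. The discarded vertices correspond to zero entries of the answer. What remains is strongly connected.

For the row vector, use weight $Q(u,v)$ on $(u,v)$, weight $b(v)$ on $(o,v)$, and weight $1-\sum_tQ(v,t)$ on $(v,o)$. The balance equations show that the stationary measure with $\pi(o)=1$ equals $b^\top(I-Q)^{-1}$ on the other vertices.

For the column vector, let $x^\top=\mathbf 1^\top(I-Q)^{-1}$. Use weight $x(u)Q(u,v)$ on $(v,u)$, weight 1 on $(u,o)$, and weight $x(u)b(u)$ on $(o,u)$. The total weight leaving $u$ is $x(u)(1-Q(u,u))$. With value 1 at $o$, the balance equations become $h=b+Qh$. By Lemma 3, it suffices to know $x$ up to $\approx_{\epsilon/(4n)}$, which the row case provides, and to compute the stationary distribution up to $\approx_{\epsilon/4}$. ∎

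## 7 Discussion and Open Problems

We have shown that the stationary distribution of any Markov chain can be computed entrywise in almost-linear time. Every part of the algorithm has polylogarithmic overhead except for the shortcut graph. There, the factor $2^{O(\sqrt{\log n})}$ balances the number of stored endpoints against the tripling in Lemma 14.

**Question 19.** Can the running time be improved to $m\operatorname{polylog}(n/\epsilon)$?

Theorem 1 computes, to any desired accuracy, the Eulerian rescaling with which the sampler of [AHSS21] begins. This suggests returning to their problem in the sequential setting.

**Question 20.** Can the shortcuts of Section 4 be strengthened to yield the first-visit edges of a walk, and hence a random arborescence, in almost-linear time?

Algorithm 2 may take $\Omega(n)$ consecutive iterations. A version of Corollary 2 with almost-linear work and $n^{o(1)}$ depth would give the same bounds for directed reachability, since an entrywise approximation identifies the zero entries.
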